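\documentclass[oneside]{amsart}
\usepackage{amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}
\newcommand{\E}{\mathbb E}
\newcommand{\ent}{\mathrm H}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title{A phase transition in the forbidden intersection problem for permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M(n,t)$ be the largest size of a family in $S_n$ in which no two permutations agree on exactly $t-1$ points. Ellis and Lifshitz proved that $M(n,t)=(n-t)!$ for $t\le c\log n/\log\log n$, and Keller, Lifshitz and Sheinfeld extended this to $t\le cn/\log n$.

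We determine exactly how far this formula remains asymptotically correct. Put $\alpha_*=(5-\sqrt5)/10$. For $t\le n/2$, we show that $M(n,t)=(1+o(1))(n-t)!$ if and only if $(\alpha_*n-t)/\sqrt n\to+\infty$. As $t$ crosses a window of width of order $\sqrt n$ around $\alpha_*n$, the ratio $M(n,t)/(n-t)!$ rises from $1$ to $3$. The upper bounds come from an approximation theorem: for $t\le0.2766n$, any such family is covered, up to an exponentially small error, by three $t$-intersecting families. The proof combines entropy, spread families and correlated sampling.
\end{abstract}

\maketitle

\section{Introduction}

Intersection problems ask how large a family can be when the intersections of its members are restricted. A family $\F\subset S_n$ is \emph{$t$-intersecting} if every two of its members agree on at least $t$ points. The basic example is a \emph{$t$-star}, which consists of the $(n-t)!$ permutations taking prescribed values at $t$ prescribed points. Deza and Frankl \cite{df} conjectured that no $t$-intersecting family is larger when $n\ge n_0(t)$, and Ellis, Friedgut and Pilpel \cite{efp} proved this. After the work of Kupavskii and Zakharov \cite{kz}, of Keller, Lifshitz, Minzer and Sheinfeld \cite{klms}, of Kupavskii \cite{kup}, and of Keller, Kupavskii, Lifshitz and Sheinfeld \cite{kkls}, the largest $t$-intersecting families are known for all $t$ once $n$ is large. Stars are optimal up to $t\approx n/2$.

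Much less is known about the analogue of the Erd\H os--S\'os problem, in which a single intersection size is forbidden. Call $\F$ \emph{$(t-1)$-intersection-free} if no two of its members agree on exactly $t-1$ points, and let $M(n,t)$ be the largest size of such a family in $S_n$. Ellis \cite{ellis} conjectured that $M(n,t)=(n-t)!$ for $n\ge n_0(t)$, and proved this for $t=2$. Ellis and Lifshitz \cite{el} proved the conjecture, in the range $t\le c\log n/\log\log n$, by approximating every $(t-1)$-intersection-free family by a $t$-intersecting one. The range was extended to $t=\tilde O(n^{1/3})$ in \cite{kz}, and to $t\le cn/\log n$ by Keller, Lifshitz and Sheinfeld \cite{kls}. The last result is deduced from a two-family statement that is false for $t\ge(1+\epsilon)n/\log_2n$. For $t$ linear in $n$, Keevash and Long \cite{kl} proved a bound of the form $(n!)^{1-\delta}$. In the other direction, examples larger than stars are given in \cite{kls} for $t=n/2-\Theta(n/\log n)$, and it is asked there whether such examples exist for substantially smaller $t$.

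In this paper we find the exact range in which the Ellis--Lifshitz theorem holds asymptotically, and we determine what happens just beyond it. Throughout, we write
\[
\alpha_*=\frac{5-\sqrt5}{10}=0.27639\ldots,\qquad \lambda=\lambda(n,t)=\frac{\alpha_*n-t}{\sqrt n}.
\]

\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ such that the following hold for all sufficiently large $n$.
\begin{enumerate}
\item If $1\le t\le\alpha_*n$, then $1\le M(n,t)/(n-t)!\le1+Ce^{-c\lambda^2}$.
\item If $\alpha_*n\le t\le0.2766n$, then $3-Ce^{-c\lambda^2}\le M(n,t)/(n-t)!\le3+e^{-cn}$.
\end{enumerate}
\end{thm}

For $t\le(\alpha_*-\epsilon)n$, the relative error in (1) is exponentially small in $n$. The following lower bounds show that for $t\ge(1/4+\epsilon)n$ an error term is necessary, and that its exponent has the right order. They also answer the question from \cite{kls} mentioned above. Let $\alpha_0=0.3176\ldots$ be the real root of $(1-\alpha)^3=\alpha$.

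\begin{prop}\label{prop:lower}
There are absolute constants $c,C>0$ such that the following hold for all $\epsilon>0$ and $n\ge n_0(\epsilon)$.
\begin{enumerate}
\item If $(1/4+\epsilon)n\le t\le n/3$, then $M(n,t)\ge(1+e^{-C(1+\lambda^2)})(n-t)!$.
\item If $\alpha_*n\le t\le n/3$, then $M(n,t)\ge(3-Ce^{-c\lambda^2})(n-t)!$.
\item If $(\alpha_0+\epsilon)n\le t\le n/2$, then $M(n,t)\ge e^{c\epsilon^2n}(n-t)!$.
\end{enumerate}
\end{prop}

Together, these results give the following.

\begin{cor}\label{cor:iff}
Let $1\le t=t(n)\le n/2$. Then $M(n,t)=(1+o(1))(n-t)!$ if and only if $\lambda\to+\infty$.
\end{cor}

As in \cite{el}, the upper bounds follow from an approximation theorem.

\begin{thm}\label{thm:approx}
There are absolute constants $c,C>0$ such that the following hold for all sufficiently large $n$. Let $1\le t\le0.2766n$, and let $\F\subset S_n$ be $(t-1)$-intersection-free.
\begin{enumerate}
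\item There are $t$-intersecting families $\J_1,\J_2,\J_3\subset S_n$ with $|\F\setminus(\J_1\cup\J_2\cup\J_3)|\le e^{-cn}(n-t)!$.
\item If $t\le\alpha_*n$, there is a $t$-intersecting family $\J\subset S_n$ with $|\F\setminus\J|\le Ce^{-c\lambda^2}(n-t)!$.
\end{enumerate}
Each of these $t$-intersecting families either is a $t$-star or has size at most $0.8(n-t)!$.
\end{thm}

The exact single-family theorems of \cite{el} and \cite{kls} follow from this in a few lines; see Remark \ref{rem:exact}.

Here is where $\alpha_*$ comes from. View a permutation as a set of $n$ cells of an $n\times n$ board. A $t$-star fixes $t$ cells and leaves a square of side $n-t$ free. Take two stars whose fixed cells share no row or column. Their free squares meet in a square of side $n-2t$, in which a typical member of either star has about $k_0=(n-2t)^2/(n-t)$ cells. A typical member also contains very few fixed cells of the other star. So once $k_0$ is well below $t$, almost all of both stars can be placed in one family. Since $(n-2t)^2-t(n-t)=5(\alpha_*n-t)((1-\alpha_*)n-t)$, we have
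\begin{equation}\label{eq:k0}
k_0=t+\beta\lambda\sqrt n\quad\text{for some }\beta\in[2,4],\qquad\text{whenever }t\le n/3.
\end{equation}

The main difficulty in Theorem \ref{thm:approx} is that a large family could consist of exponentially many pieces, each exponentially sparse in its own star. Two such pieces need not conflict, so many pieces have to be compared at once. We first prove a rough structure theorem for codes, by an entropy argument modelled on the rank argument of Frankl and F\"uredi \cite{ff}. This lets us cut $\F$ into pieces whose shadows are almost disjoint. We then sample a uniform member of every star from one common source of randomness, in such a way that among any $10^5$ of the samples, two have more than $t$ common cells. This shows that $\F$ is dense in some star. Finally, we analyse pairs of stars in which $\F$ is dense, and apply the peeling method of \cite{kz,kup}. Exact intersection sizes are produced throughout by the theorem of Keevash and Long. No representation theory is used.

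Section \ref{sec:tools} contains notation and known tools, and Section \ref{sec:exact} two consequences of the Keevash--Long theorem. Section \ref{sec:codes} treats codes, Section \ref{sec:dense} finds a dense star, and Section \ref{sec:pairs} treats pairs of dense stars. Theorem \ref{thm:approx} is proved in Section \ref{sec:approx}, and Proposition \ref{prop:lower} and Theorem \ref{thm:main} in Section \ref{sec:main}. Section \ref{sec:conc} describes what remains open.

\section{Background and tools}\label{sec:tools}

We always assume that $n$ is sufficiently large, and we write $\ell=t-1$. Logarithms are natural unless a base is shown. All asymptotic notation is uniform in $t$ and in the families considered.

A \emph{word} on $B\subset[n]$ is a map $B\to[n]$, identified with its graph, a set of cells of $[n]^2$. We call the first coordinate of a cell its \emph{row} and the second its \emph{column}. Thus $|a\cap b|$ is the number of agreements of the words $a$ and $b$. We write $x_B$ for the restriction of $x$ to $B$, and distance always means Hamming distance. A \emph{code} is a set of words with a common domain. It is \emph{$k$-intersection-free} if no two distinct members have exactly $k$ agreements. For a family $\cC$ of sets, put
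\[
\cC(a)=\{x\setminus a:\ a\subset x\in\cC\}.
\]

An injective word $a$ is a \emph{partial permutation}. Its \emph{star} is $\langle a\rangle=\{\sigma\in S_n:a\subset\sigma\}$. Its \emph{free square} $R(a)$ is the set of cells that share no row or column with $a$. The family $S_n(a)$ consists of the perfect matchings of $R(a)$, and for $\cP\subset S_n(a)$ we write $\mu(\cP)=|\cP|/(n-|a|)!$.

A nonempty family $\G$ is \emph{$r$-spread} if $|\G(u)|\le r^{-|u|}|\G|$ for every set $u$. We call it \emph{spread} if it is $(\log n)^2$-spread. The following consequence of the spread lemma is standard \cite{kz}.

\begin{lem}\label{lem:spread}
If $\G_1,\G_2$ are spread families of sets of size at most $n$, then some $y_1\in\G_1$ and $y_2\in\G_2$ are disjoint.
\end{lem}

\begin{proof}
We use the theorem of Alweiss, Lovett, Wu and Zhang \cite{alwz} in the form due to Tao (see \cite[Theorem 4]{kz}). For an $r$-spread family of sets of size at most $n$, it says that a $(jp)$-random set contains a member with probability at least $1-n(5/\log_2(rp))^j$. For $j=\lceil\log_2 4n\rceil$, $p=1/(2j)$ and $r=(\log n)^2$, this is at least $3/4$. Apply it to $\G_1$ with a $\frac12$-random set, and to $\G_2$ with the complement of that set.
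\end{proof}

A word $a$ is a \emph{kernel} of a code $\cC$ if $\cC(a)$ has a spread subfamily. Lemma \ref{lem:spread} gives:
\begin{equation}\label{eq:kernels}
\text{if $\cC$ is $k$-intersection-free, then so is the set of its kernels with any given domain.}
\end{equation}

\begin{thm}[Keevash and Long {\cite[Theorem 3]{kl}}]\label{thm:kl}
For every $\epsilon\in(0,1/2)$ there is $\delta(\epsilon)>0$ with the following property. If $q\ge3$, $d$ is an integer with $\epsilon m<d<(1-\epsilon)m$, and $\cC\subset[q]^m$ has more than $q^{(1-\delta(\epsilon))m}$ members, then two members of $\cC$ are at distance exactly $d$.
\end{thm}

We also need the usual martingale concentration inequality \cite{maurey,mcd}. The second assertion below follows by applying the first to the distance from $\cE$.

\begin{lem}\label{lem:conc}
Let $\Omega$ be $S_m$ or $[q]^m$, with the uniform measure. If $f:\Omega\to\mathbb R$ is $1$-Lipschitz, then $\Pr[|f-\E f|\ge s]\le2e^{-s^2/(8m)}$. If $\cE\subset\Omega$ has measure at least $e^{-\Gamma}$, where $\Gamma\ge1$, then at least $99\%$ of $\Omega$ lies within distance $11\sqrt{\Gamma m}$ of $\cE$.
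\end{lem}

For very small sets we use the following expansion bound.

\begin{lem}\label{lem:expand}
Let $\emptyset\ne\cP\subset S_m$ and $2\le d\le m$, and let $\cP^+$ be the set of permutations within distance $d$ of $\cP$. Then $\mu(\cP^+)\ge\mu(\cP)^{1-d(d-1)/(m(m-1))}$.
\end{lem}

\begin{proof}
Write $\mathrm D$ for relative entropy with respect to the uniform measure. Carlen, Lieb and Loss \cite{cll} proved that $\E_{\sigma\in S_i}\prod_gf_g(\sigma(g))\le\prod_g\|f_g\|_2$ for nonnegative functions $f_1,\dots,f_i$ on $[i]$, the norms being taken in the uniform probability measure. Given a random $X\in S_i$, take $f_g(y)=(i\Pr[X(g)=y])^{1/2}$. The Gibbs variational inequality then gives $\sum_g\mathrm D(X(g))\le2\mathrm D(X)$.

Now reveal a uniform member of $\cP$ row by row, in a random order. Let $D_i$ be the expected relative entropy of the conditional law of the unrevealed part when $i$ rows remain. Then $D_m=\log(1/\mu(\cP))$, and the chain rule gives $D_i-D_{i-1}\le2D_i/i$. Hence $D_d\ge D_m\,d(d-1)/(m(m-1))$. For some set of $m-d$ rows, the restriction to these rows has relative entropy at most $D_m-D_d$, so its support has measure at least $e^{-(D_m-D_d)}$. Every permutation whose restriction lies in this support belongs to $\cP^+$.
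\end{proof}

\section{Tools for attaining an exact intersection size}\label{sec:exact}

In this section and the next, the entropy $\ent$ is taken to base $n$. Our first lemma extends Theorem \ref{thm:kl} to distributions of low rate whose coordinates are nearly independent.

\begin{lem}\label{lem:lowrate}
There is an absolute $\delta_1>0$ such that the following holds for all large $n$ and $w$. Let $Y$ be a random element of $[n]^w$ with
\[
\ent(Y)\ge w/24,\qquad\sum_g\ent(Y_g)-\ent(Y)\le\delta_1w.
\]
Then for every integer $d\in[w/200,w/90]$, the support of $Y$ contains two words at distance $d$.
\end{lem}

\begin{proof}
Let $q=\lfloor n^{1/200}\rfloor$, let $P_g$ be the law of $Y_g$, and let $P=\prod_gP_g$. Call a letter \emph{light at $g$} if its $P_g$-probability is at most $1/q$. Fewer than $q$ letters are not light, so $\ent(Y_g)\le\log_n2+1/200+\Pr[Y_g\text{ is light}]$. The expected number of light coordinates of $Y$ is therefore at least $0.036w$.

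Let $\cE$ be the set of words in the support with at least $v=\lceil w/50\rceil$ light coordinates, so that $\Pr[Y\in\cE]\ge1/100$. The relative entropy of $Y$ with respect to $P$ is at most $\delta_1w$, and is at least $\Pr[Y\in\cE]\log_n(1/P(\cE))-\log_n2$. Thus $P(\cE)\ge2^{-100}n^{-100\delta_1w}$. Hence there is a set $V$ of $v$ coordinates such that the set $\cE'$ of words in $\cE$ that are light throughout $V$ has $P(\cE')\ge n^{-101\delta_1w}$.

We define a random map $\phi:[q]^V\to[n]^w$, independently in each coordinate. For $g\notin V$, the $g$th coordinate of $\phi$ is a constant drawn from $P_g$. For $g\in V$, divide $\mathbb R/\mathbb Z$ into half-open arcs, one for each letter, with lengths given by $P_g$. Choose $\theta_g\in\mathbb R/\mathbb Z$ uniformly, and let $\phi(u)_g$ be the letter at $\theta_g+u_g/q$.

Each $\phi(u)$ has law $P$. So for some outcome, $|\phi^{-1}(\cE')|\ge q^vn^{-101\delta_1w}=q^{(1-O(\delta_1))v}$. A light letter arises from at most one value of $u_g$, so $\phi$ preserves distances on $\phi^{-1}(\cE')$. Since $v/5<d<4v/5$, Theorem \ref{thm:kl} applies if $\delta_1$ is small enough.
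\end{proof}

The second lemma says that Theorem \ref{thm:kl} survives small modifications of the words. It is a variant of \cite[Theorem 8]{kl}, with essentially the same proof.

\begin{lem}\label{lem:repair}
There is an absolute $\kappa\in(0,1/10)$ such that the following holds. Let $D,Z\subset[n]$, with $|D|=2w$, $w\ge1/\kappa$ and $|Z|\ge\sqrt n$. Let $\Y\subset Z^D$ have at least $|Z|^{(1-\kappa)2w}$ members. Let $u_1,u_2$ be words with domains disjoint from $D$, such that $\bigl||u_1\cap u_2|+w-\ell\bigr|\le\kappa w$. Suppose that for each $z\in\Y$ and $i\in\{1,2\}$ we are given a word $b_i(z)$ with
\[
|b_i(z)\triangle(u_i\cup z)|\le\kappa w.
\]
Then $|b_1(z)\cap b_2(z')|=\ell$ for some $z,z'\in\Y$.
\end{lem}

\begin{proof}
Let $E$ be the set of rows that meet one of the two symmetric differences, so $|E|\le2\kappa w$. Label $z$ by the two symmetric differences together with $z_{E\cap D}$. There are at most $(n^2+1)^{4\kappa w}\le|Z|^{18\kappa w}$ labels, so some label is shared by at least $|Z|^{(1-10\kappa)2w}$ words.

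Within this class, $b_i(z)$ is constant on the rows of $E$, and coincides with $u_i\cup z$ on the other rows. So for $z,z'$ in the class,
\[
|b_1(z)\cap b_2(z')|=|u_1\cap u_2|+|z\cap z'|+e,
\]
where $e$ is a constant with $|e|\le2\kappa w$. We therefore need $z$ and $z'$ to be at a prescribed distance, which is within $3\kappa w$ of $w$. Theorem \ref{thm:kl} supplies them if $10\kappa<\delta(1/4)$.
\end{proof}

\section{A rough structure theorem for codes}\label{sec:codes}

\begin{prop}\label{prop:codes}
Let $\sqrt n\le m\le n$ and $0\le k\le0.3m$, and put $\zeta=m\log\log n/\log n$, so that $n^\zeta=(\log n)^m$. Let $\cC\subset[n]^m$ be $k$-intersection-free.
\begin{enumerate}
\item We have $|\cC|\le n^{m-k+O(\zeta)}$.
\item If $m=n$, $k\le0.28n$ and $|\cC|\ge n^{n-k-\zeta}$, then there is a word $a$ with $|a|=k+O(\zeta)$ and $|\cC(a)|\ge n^{n-k-O(\zeta)}$.
\end{enumerate}
\end{prop}

\begin{proof}
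We write $X\lesssim Y$ for $X\le Y+O(\zeta)$, and $X\approx Y$ for $X=Y+O(\zeta)$. We may assume that $|\cC|\ge n^{m-k-\zeta}$.

\medskip\noindent\emph{Step 1: choosing a projection.}
Choose $A\subset[m]$ and a nonempty $k$-intersection-free code $\K\subset\{x_A:x\in\cC\}$ so as to maximize $\log_n|\K|-\frac{11}{20}|A|$. Put $h_0=\log_n|\K|$. Comparing with $\cC$ itself gives
\begin{equation}\label{eq:h0}
m-k-\zeta\le\log_n|\cC|\le h_0+\tfrac{11}{20}(m-|A|).
\end{equation}
As $|A|\ge h_0$, it follows that
\begin{equation}\label{eq:room}
h_0\gtrsim m-\tfrac{20}9k\ge k+m/30.
\end{equation}
In the rest of the proof, `kernel' means kernel of $\K$. By \eqref{eq:kernels} and maximality, the number of kernels with domain $B\subset A$ is at most $n^{h_0-\frac{11}{20}|A\setminus B|}$.

\medskip\noindent\emph{Step 2: typical words.}
For $x\in\K$ and $B,U\subset A$, put $h(B)=h_x(B)=\log_n(|\K|/|\K(x_B)|)$ and $h(U\mid B)=h(U\cup B)-h(B)$. The function $h$ is increasing, with $h(\emptyset)=0$ and $h(A)=h_0$. We claim that at least half of the words $x\in\K$ are \emph{typical}, meaning that they satisfy the following.
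\begin{itemize}
\item[(T1)] $h(U\mid B')\lesssim h(U\mid B)\lesssim|U|$ whenever $B\subset B'$.
\item[(T2)] If $x_B$ is a kernel, then $\frac{11}{20}|A\setminus B|\lesssim h_0-h(B)$.
\item[(T3)] For every $I\subset A$ there is $\bar I\supset I$ such that $x_{\bar I}$ is a kernel and $h(\bar I)\approx h(I)$.
\end{itemize}

Let $x$ be uniform in $\K$. Summing over the possible restrictions of $x$ gives
\[
\E\,n^{h(B\cup B')+h(B\cap B')-h(B)-h(B')}\le1,\qquad\E\,n^{h(U\mid B)}\le n^{|U|}
\]
for all $B,B',U$. Also $\E[n^{h(B)}1_{\{x_B\text{ is a kernel}\}}]$ is the number of kernels with domain $B$. Since $n^\zeta$ is much larger than $4^m$, Markov's inequality, a union bound and the monotonicity of $h$ give (T1) and (T2) with probability $1-o(1)$.

For (T3), fix $I$ and a word $a$ on $I$. Let $\cE$ be the set of $x\in\K$ containing $a$ for which there is no kernel $x_B$ with $B\supset I$ and $h_x(B)\le h_x(I)+3\zeta$. If $\cE\ne\emptyset$, choose $b\supset a$ maximizing $|\cE(b)|(\log n)^{2|b|}$. Then $\cE(b)$ is spread, so $b$ is a kernel contained in a member of $\cE$. Hence
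\[
|\cE|\le n^{2\zeta}|\cE(b)|\le n^{2\zeta}|\K(b)|<n^{-\zeta}|\K(a)|.
\]
Summing over $a$ and $I$ proves the claim. For each typical $x$ and each $I$, we fix a choice of $\bar I$.

\medskip\noindent\emph{Step 3: free coordinates.}
Fix a typical $x$. Choose $G\subset A$ maximizing $h(G)-|G|/2$, and put $N=A\setminus G$. Then $h(D\mid G\setminus D)\ge|D|/2$ for $D\subset G$, and $h(U\mid G)\le|U|/2$ for $U\subset N$. For $U=A\setminus\bar G$ we obtain
\[
\tfrac{11}{20}|U|\lesssim h(U\mid\bar G)\lesssim h(U\mid G)\le|U|/2,
\]
so $|U|\approx0$. Therefore
\begin{equation}\label{eq:G}
h_0\approx h(\bar G)\approx h(G)\lesssim|G|.
\end{equation}

Next we show that
\begin{equation}\label{eq:free}
h(D\mid A\setminus D)\gtrsim|D|/11\qquad\text{for all }D\subset G.
\end{equation}
Put $I=G\setminus D$ and $y=h_0-h(\bar I)$, so that $y\approx h(D\mid I)\ge|D|/2$. Since $\bar I\cup D\supset G$ and $\bar I\cup N\supset A\setminus D$, (T1) gives
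\[
|D\setminus\bar I|\gtrsim y,\qquad|N\setminus\bar I|\gtrsim y-h(D\mid A\setminus D).
\]
The two left-hand sides add up to $|A\setminus\bar I|$, and $|A\setminus\bar I|\lesssim\frac{20}{11}y$ by (T2). Hence $h(D\mid A\setminus D)\gtrsim\frac2{11}y$, which proves \eqref{eq:free}.

For any $I\subset A$, the set $D=G\cap(\bar I\setminus I)$ satisfies $h(D\mid A\setminus D)\lesssim h(D\mid I)\approx0$. So \eqref{eq:free} yields
\begin{equation}\label{eq:closure}
|G\cap(\bar I\setminus I)|\approx0\qquad\text{for all }I\subset A.
\end{equation}

\medskip\noindent\emph{Step 4: few coordinates are free.}
Let $\K'$ be a set of at least $2^{-m-1}|\K|$ typical words that all give the same $G$. We claim that for this $G$ we have $|N|\gtrsim k$.

Let $Y$ be uniform in $\K'$. For $D\subset G$, \eqref{eq:free} shows that $Y_{A\setminus D}$ takes at most $n^{h_0-|D|/11+O(\zeta)}$ values. Hence
\begin{equation}\label{eq:Hfree}
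\ent(Y_D\mid Y_{A\setminus D})\gtrsim|D|/11.
\end{equation}
Put $L=\lceil48/\delta_1\rceil$ and $w=\lceil C\zeta\rceil$, where $C$ is a large absolute constant. The implied constants in this step do not depend on $C$. Suppose for a contradiction that $|N|<k-w$. By \eqref{eq:room} and \eqref{eq:G}, we can choose $W_0$ with $N\subset W_0\subset A$ and $|W_0|=k-w+\lfloor w/100\rfloor$, and then $|A\setminus W_0|\ge m/40>(L+1)w$.

We make $w$ coordinates nearly independent by conditioning on others, as in the correlation rounding of \cite{rt}. Order $A\setminus W_0$ at random as $g_1,g_2,\dots$, and let $e_i$ be the expectation of $\ent(Y_{g_{i+1}}\mid Y_{W_0},Y_{g_1},\dots,Y_{g_i})$. The $e_i$ lie in $[0,1]$ and are non-increasing. So $e_i-e_{i+w}\le1/L$ for some $i<Lw$. Put $W=W_0\cup\{g_1,\dots,g_i\}$ and $D=\{g_{i+1},\dots,g_{i+w}\}$. By the chain rule, some ordering satisfies
\[
\sum_{g\in D}\ent(Y_g\mid Y_W)-\ent(Y_D\mid Y_W)\le w/L.
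\]
Fix such $W$ and $D$.

Let $U=\overline{W_0\cup D}\setminus(W_0\cup D)$, a random set determined by $Y$. It is contained in $G$, so $|U|\approx0$ by \eqref{eq:closure}. Hence the word $Y_U$, together with its domain, has entropy $O(\zeta)$. Put $Z=(Y_W,Y_U)$. For large $C$, \eqref{eq:Hfree} and the last display give
\[
\ent(Y_D\mid Z)\ge w/12,\qquad\sum_{g\in D}\ent(Y_g\mid Z)-\ent(Y_D\mid Z)\le2w/L.
\]
Subtract $L/48$ times the second inequality from the first, and average. We find a value $z$ such that, conditionally on $Z=z$, the first quantity is at least $w/24$ and the second is at most $48w/L\le\delta_1w$.

Given $Z=z$, the set $B=W_0\cup D\cup U$ and the word $Y_{B\setminus D}$ are fixed, and $Y_B$ is a kernel. Moreover, $|B|-k=\lfloor w/100\rfloor+|U|$ lies in $[w/200,w/90]$. By Lemma \ref{lem:lowrate}, two values of $Y_B$ are at distance $|B|-k$, that is, they have exactly $k$ agreements. This contradicts \eqref{eq:kernels}, and proves the claim.

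By \eqref{eq:G} we now have $h_0\lesssim|G|\lesssim|A|-k$. Together with \eqref{eq:h0}, this gives
\begin{equation}\label{eq:final}
\log_n|\cC|\lesssim m-k-\tfrac9{20}(m-|A|),
\end{equation}
which proves (1).

\medskip\noindent\emph{Step 5: proof of (2).}
Under the hypotheses of (2), inequalities \eqref{eq:h0}, \eqref{eq:G} and \eqref{eq:final} force $|A|\approx n$, $|N|\approx k$ and $h_0\approx|G|\approx n-k$. Part (1) applies to the kernels with any given domain $B$ of size at least $0.95n$. By Markov's inequality, as in Step 2, some $x\in\K'$ therefore satisfies
\begin{equation}\label{eq:T4}
h(B)\lesssim|B|-k\quad\text{whenever $x_B$ is a kernel and $|B|\ge0.95n$.}
\end{equation}
Fix this $x$.

Let $D\subset G$ with $|D|\le n/40$, and put $I=G\setminus D$. Since $h(G)\approx|G|$, (T1) gives $h(\bar I)\approx h(I)\approx|I|$. By (T2) we have $|A\setminus\bar I|\lesssim\frac{20}{11}|D|\le n/22$, so $|\bar I|\ge0.95n$. Thus $|\bar I\setminus I|\gtrsim k$ by \eqref{eq:T4}, and \eqref{eq:closure} gives $|N\setminus\bar I|\approx0$. It follows that $h(A\setminus D)\lesssim h(\bar I)\approx|I|$, that is, $h(D\mid A\setminus D)\gtrsim|D|$.

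Partition $G$ into at most $41$ such sets $D_j$. By (T1),
\[
h_0-h(N)=\sum_jh(D_j\mid N\cup D_1\cup\dots\cup D_{j-1})\gtrsim\sum_j|D_j|=|G|\approx h_0.
\]
So $h(N)\approx0$, and $a=x_N$ satisfies $|\cC(a)|\ge|\K(a)|=n^{h_0-h(N)}\ge n^{n-k-O(\zeta)}$.
\end{proof}

\section{Finding a star in which the family is dense}\label{sec:dense}

In Sections \ref{sec:dense}--\ref{sec:approx} we assume that $1\le t\le0.2766n$ and that $\F\subset S_n$ is $\ell$-intersection-free. We put $\xi=n\log\log n/\log n$. The aim of this section is the following.

\begin{prop}\label{prop:dense}
Let $\gamma\in(0,1)$ be fixed. If $|\F|\ge\exp(-10^{-12}\gamma n)(n-t)!$, then there is a partial permutation $a$ with $|a|=t+O(\xi)$ and $\mu(\F(a))\ge e^{-\gamma n}$.
\end{prop}

Note that $m!=n^{m-o(\xi)}$ for $2n/3\le m\le n$. So by Proposition \ref{prop:codes}(2), there is an absolute $C_1\ge1$ such that for every $\F'\subset\F$ with $|\F'|\ge e^{-2n}(n-t)!$, some partial permutation $a$ satisfies
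\begin{equation}\label{eq:rough}
\bigl||a|-\ell\bigr|\le C_1\xi,\qquad\mu(\F'(a))\ge n^{-C_1\xi}.
\end{equation}
We first account for $\F$, up to a subexponential factor, by stars that are well separated.

\begin{lem}\label{lem:pieces}
Let $C\ge C_1+1$ be fixed, and suppose that $|\F|\ge e^{-n}(n-t)!$. Then there are partial permutations $a_1,\dots,a_N$ of size $t+O(C\xi)$, with $N\le n^{C_1\xi}+1$, such that $\mu(\F(a_i))\ge n^{-C_1\xi}$ for all $i$, $|a_i\cap a_j|\le\ell-C\xi$ for all $i\ne j$, and
\[
\sum_i\mu(\F(a_i))\ge e^{-o(n)}\min\{1,|\F|/(n-t)!\}.
\]
\end{lem}

\begin{proof}
Let $k=\min\{\ell,\lceil C\xi\rceil\}$, and call a partial permutation $a$ \emph{admissible} if $\ell-k\le|a|\le\ell+9C\xi$. Start with $\F_1=\F$. At step $i$, choose an admissible $a_i$ maximizing $\mu_i=\mu(\F_i(a_i))$. Obtain $\F_{i+1}$ from $\F_i$ by deleting all $\sigma$ with $|\sigma\cap a_i|\ge\ell-k$. Stop as soon as $|\F_{i+1}|<|\F|/2$ or $\mu_1+\dots+\mu_i\ge1$.

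By \eqref{eq:rough} we have $\mu_i\ge n^{-C_1\xi}$, which bounds the number $N$ of steps. For $j>i$, the word $a_j$ lies in a member of $\F_{i+1}$, so $|a_i\cap a_j|<\ell-k$. In particular, $k\ge C\xi$ if $N\ge2$. It remains to show that step $i$ deletes at most $e^{o(n)}\mu_i(n-t)!$ permutations. Since $a_i$ has $e^{o(n)}$ subsets $b$ of size $\ell-k$, it suffices to prove this bound for the size of each $\G=\F_i(b)$.

The code $\G$ is $k$-intersection-free and has length $n-\ell+k$. We may assume that $|\G|\ge n^{n-\ell-C\xi}$, since otherwise $|\G|\le\mu_i(n-t)!$. Fix a set $I$ of $\lceil4C\xi\rceil$ rows outside $\dom b$. Call a kernel $u$ of $\G$ \emph{short} if $I\subset\dom u$ and $|u|\le9C\xi$.

Let $\G'$ be the set of members of $\G$ that contain no short kernel, and suppose that $|\G'|\ge|\G|/2$. Choose $u$ with $I\subset\dom u$ maximizing $|\G'(u)|n^{|u|/2}$. Then $\G'(u)$ is $\sqrt n$-spread, and
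\[
n^{n-\ell+k-|u|/2}\ge|\G'(u)|n^{|u|/2}\ge|\G'|n^{-|I|/2}.
\]
So $|u|\le|I|+2k+2C\xi+2\le9C\xi$. Thus $u$ is a short kernel contained in a member of $\G'$, which is absurd. Hence at least half of the members of $\G$ contain a short kernel.

Short kernels have $e^{o(n)}$ possible domains $B$, and $k\le0.3|B|$ for each of them. By \eqref{eq:kernels} and Proposition \ref{prop:codes}(1), at most $n^{|B|-k}(\log n)^{O(|B|)}=n^{|B|-k}e^{o(n)}$ kernels have domain $B$. For each such kernel $u$ the word $b\cup u$ is admissible, so
\[
|\G(u)|\le\mu_i(n-\ell+k-|B|)!\le\mu_i\,n^{k-|B|}e^{o(n)}(n-t)!.
\]
Summing over the short kernels gives $|\G|\le e^{o(n)}\mu_i(n-t)!$.
\end{proof}

For $\cP\subset S_n(a)$, let $\partial\cP$ be the family of all subsets of members of $\cP$. Put $\rho=(C_1+2)\xi$, and call $\cP$ \emph{thick} if $|\cP(T)|\ge n^{n-|a|-|T|-\rho}$ for every $T\in\partial\cP$. We can make a family thick by repeatedly deleting all members that contain an offending $T$. This deletes at most $2^nn^{n-|a|-\rho}$ members in total. So if $|a|\le n/3$ and $\mu(\F(a))\ge n^{-C_1\xi}$, then $\F(a)$ has a thick subfamily of at least half its size.

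Thick families in separated stars have almost disjoint shadows. Put $s=\lceil0.27665n\rceil$.

\begin{lem}\label{lem:shadows}
There are absolute constants $C_2,\delta_2>0$ such that the following holds. Let $|a_1|,|a_2|\le n/3$ and $|a_1\cap a_2|\le\ell-C_2\xi$, and let $\cP_i\subset\F(a_i)$ be thick for $i=1,2$. Then a uniform member of $S_n(a_1)$ has an $s$-element subset in $\partial\cP_1\cap\partial\cP_2$ with probability at most $n^{-\delta_2n}$.
\end{lem}

\begin{proof}
Let $\delta=\delta(10^{-5})/2$. It is enough to show that at most $n^{(1-\delta)s}$ members of $\partial\cP_1\cap\partial\cP_2$ have any given domain of size $s$. The probability is then at most $2^nn^{(1-\delta)s}(n/3)^{-s}\le n^{-\delta n/4}$.

Suppose otherwise. Put $j=\ell-|a_1\cap a_2|$ and $d=\lceil1.0001j\rceil\le s$. By the Loomis--Whitney inequality, there are a set $D$ of $d$ rows and a set $\Y\subset\partial\cP_1\cap\partial\cP_2$ of more than $n^{(1-\delta)d}$ words on $D$.

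Choose words $u_1\supset a_1$ and $u_2\supset a_2$ on $[n]\setminus D$, uniformly and independently. For each $y\in\Y$, thickness shows that both $u_1\cup y$ and $u_2\cup y$ lie in $\F$ with probability at least $n^{-2\rho}$. On the other hand, $e=|u_1\cap u_2|-|a_1\cap a_2|$ exceeds $3\rho$ with probability at most $2^nn^{-3\rho}\le n^{-2\rho}/2$. So there are $u_1,u_2$ with $0\le e\le3\rho$ such that at least $n^{-2\rho}|\Y|/2$ words $y$ have $u_1\cup y,u_2\cup y\in\F$.

If $C_2$ is large, this number exceeds $n^{(1-2\delta)d}$, and $10^{-5}d<d-j+e<d/2$. By Theorem \ref{thm:kl}, two of these words $y,y'$ have exactly $j-e$ agreements. Then $u_1\cup y$ and $u_2\cup y'$ have exactly $\ell$ agreements, a contradiction.
\end{proof}

We now compare all the stars at once. The idea of sampling from many distributions with shared randomness goes back to Broder \cite{broder}; see also \cite{bghkrs}.

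\begin{proof}[Proof of Proposition \ref{prop:dense}]
Apply Lemma \ref{lem:pieces} with $C=\max\{C_1+1,C_2\}$, and suppose that $\mu(\F(a_i))<e^{-\gamma n}$ for all $i$. Let $\cP_i\subset\F(a_i)$ be thick, with at least half the size of $\F(a_i)$. Let $\cP_i^+$ be the set of members of $S_n(a_i)$ within distance $10^{-5}n$ of $\cP_i$. By Lemma \ref{lem:expand},
\begin{equation}\label{eq:blowup}
\sum_i\mu(\cP_i^+)\ge\sum_i\mu(\cP_i)^{1-10^{-11}}\ge\exp\bigl(10^{-11}\gamma n-10^{-12}\gamma n-o(n)\bigr).
\end{equation}
We shall reach a contradiction by showing that the left-hand side is bounded.

Let
\[
(p_1,\dots,p_6)=(0.5233,\ 0.04,\ 0.0256,\ 0.018,\ 0.0135,\ 0.0106).
\]
The numbers $r_v=0.7234-p_1-\dots-p_{v-1}$ are $0.7234$, $0.2001$, $0.1601$, $0.1345$, $0.1165$ and $0.103$. One checks that
\begin{equation}\label{eq:numbers}
p_v<r_v^2\quad(1\le v\le6),\qquad\sum_vp_v^2=0.27671686.
\end{equation}

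Let $\omega_1,\dots,\omega_6$ be independent uniform members of $S_n$. For each $i$ we build a matching $\sigma_i$ in $R(a_i)$ in six rounds. In round $v$, consider the cells of $\omega_v\cap R(a_i)$ whose row and column have not yet been used by $\sigma_i$. Add a uniformly random set $X_{i,v}$ of $\lceil p_vn\rceil$ of these cells; if there are too few, then $i$ \emph{fails}. After the sixth round, complete $\sigma_i$ uniformly at random to a perfect matching of $R(a_i)$.

At the start of round $v$, at least $(r_v-o(1))n$ rows of $R(a_i)$ are unused, and as many columns. By \eqref{eq:numbers} and Lemma \ref{lem:conc}, each $i$ fails with probability $o(1)$. The law of the procedure for $i$ is invariant under permuting the columns of $R(a_i)$. So, given that $i$ does not fail, $\sigma_i$ is uniform in $S_n(a_i)$. Let $\Lambda$ be the set of $i$ that do not fail and have $\sigma_i\in\cP_i^+$. Then
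\[
\E|\Lambda|=(1-o(1))\sum_i\mu(\cP_i^+).
\]

For each $v$, all the sets $X_{i,v}$ lie in the $n$-element set $\omega_v$. By the Cauchy--Schwarz inequality,
\[
\sum_{i,j\in\Lambda}|\sigma_i\cap\sigma_j|\ge\sum_v\sum_{i,j\in\Lambda}|X_{i,v}\cap X_{j,v}|\ge|\Lambda|^2n\sum_vp_v^2\ge0.27671|\Lambda|^2n.
\]
The terms with $i=j$ contribute at most $|\Lambda|n$. So if $|\Lambda|\ge10^5$, there are distinct $i,j\in\Lambda$ with $|\sigma_i\cap\sigma_j|\ge0.2767n$. Deleting at most $2\cdot10^{-5}n$ cells from this intersection leaves a member of $\partial\cP_i\cap\partial\cP_j$, of size at least $s$. By Lemma \ref{lem:shadows}, we get $\Pr[|\Lambda|\ge10^5]\le N^2n^{-\delta_2n}$. Hence $\E|\Lambda|\le10^5+N^3n^{-\delta_2n}=O(1)$, contradicting \eqref{eq:blowup}.
\end{proof}

\section{Pairs of dense stars}\label{sec:pairs}

We first consider stars whose fixed parts are close. Following \cite{klms,kls}, up to normalization, call a nonempty family $\cP\subset S_n(a)$ \emph{$\theta$-global} if $\mu(\cP(u))\le e^{\theta|u|}\mu(\cP)$ for every partial permutation $u\subset R(a)$.

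\begin{lem}\label{lem:near}
There is an absolute $\eta>0$ such that the following holds. Let $a_1,a_2$ be partial permutations, possibly equal, of size at most $t+\eta n$. Suppose that each $\F(a_i)$ has an $\eta$-global subfamily $\cP_i$. If $|a_1\cap a_2|\ge t-\eta n$, then $|a_1\cap a_2|\ge t$.
\end{lem}

\begin{proof}
Choose $j_0$ large in terms of $\kappa$, and then $\eta$ small in terms of $j_0$. Suppose that $j=\ell-|a_1\cap a_2|$ satisfies $0\le j\le\eta n$. Note that $|a_i\setminus a_{3-i}|\le2\eta n$.

It suffices to find partial permutations $b_i\supset a_i$, with $|b_i\setminus a_i|\le3j$ and $|b_1\cap b_2|=\ell$, such that each $\F(b_i)$ has a $1$-global subfamily. Indeed, put $m=n-|b_i|\ge2n/3$. The proportion of that subfamily which contains a given $u$ is at most $e^{|u|}(m-|u|)!/m!\le(e^2/m)^{|u|}$. Since $|b_{3-i}\setminus b_i|\le5\eta n$, at least half of its members are disjoint from $b_{3-i}$, and these members form a spread family. Lemma \ref{lem:spread} then gives two members of $\F$ whose intersection is $b_1\cap b_2$, a contradiction.

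Let $d=j$ if $j<j_0$, and $d=2j$ otherwise. Let $D$ be a set of $d$ rows outside $\dom a_1\cup\dom a_2$. Let $Z$ be the set of columns that meet $R(a_1)\cup R(a_2)$. The partial permutations on $D$ that lie in $R(a_i)$ form a proportion $e^{-O(\eta d)}$ of $Z^D$. Let $\G_i$ consist of those partial permutations $y$ among them with $\mu(\cP_i(y))\ge\mu(\cP_i)/2$. The ratio $\mu(\cP_i(y))/\mu(\cP_i)$ has mean $1$ and is at most $e^{\eta d}$. So it is at least $1/2$ with probability at least $1/(2e^{\eta d}-1)\ge e^{-2\eta d}$. Thus $\G_i$ has measure $e^{-O(\eta d)}$ in $Z^D$.

For $y\in\G_i$, choose a partial permutation $v=v_i(y)\subset R(a_i\cup y)$ maximizing $\mu(\cP_i(y\cup v))e^{-|v|}$. Then $\cP_i(y\cup v)$ is $1$-global. Also $e^{|v|}/2\le e^{\eta(d+|v|)}$, so
\[
|v_i(y)|\le(\log2+\eta d)/(1-\eta).
\]

If $j<j_0$, then every $v_i(y)$ is empty, and both $\G_i$ have measure greater than $1/2$. Take $y\in\G_1\cap\G_2$ and $b_i=a_i\cup y$.

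If $j\ge j_0$, then $|v_i(y)|\le\kappa j/2$. By Lemma \ref{lem:conc}, for at least half of the words $z\in Z^D$ there are $y_1\in\G_1$ and $y_2\in\G_2$ within distance $\kappa j/4$ of $z$. For these $z$ put $b_i(z)=a_i\cup y_i\cup v_i(y_i)$. Lemma \ref{lem:repair}, with $w=j$ and $u_i=a_i$, gives the required $b_1$ and $b_2$.
\end{proof}

For stars that are far apart, we show that the obstruction described in the Introduction is the only one.

\begin{lem}\label{lem:far}
There is an absolute constant $C_3$ such that the following holds. Let $\Gamma\ge1$ and $\Delta=\sqrt{\Gamma n}$. Let $a_1,a_2$ be partial permutations with $|a_1|\le|a_2|\le n/3$ and $|a_1\cap a_2|\le\ell-C_3\Delta$, such that $\mu(\F(a_i))\ge e^{-\Gamma}$ for $i=1,2$. Then
\[
\frac{|R(a_1)\cap R(a_2)|}{n-|a_1|}\le t+C_3\Delta.
\]
\end{lem}

\begin{proof}
Suppose not. Let $Q$ be the rectangle $R(a_1)\cap R(a_2)$. Put $w=\lfloor C_3\Delta/2\rfloor$ and $k=\ell-|a_1\cap a_2|+w$, so that $k\ge2w$. A uniform member of $S_n(a_i)$ has on average $|Q|/(n-|a_i|)\ge k+w$ cells in $Q$. By Lemma \ref{lem:conc}, it has at least $k$ cells there with probability at least $1/2$.

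Let $\sigma_i$ be uniform among the members of $S_n(a_i)$ with at least $k$ cells in $Q$, and let $T_i$ be a uniform $k$-subset of $\sigma_i\cap Q$. The law of $(\sigma_i,T_i)$ is invariant under permuting the rows or the columns of $Q$. So $T_i$ is uniform among the partial permutations of size $k$ in $Q$. We may therefore couple the two pairs so that $T_1=T_2=T$, with $\sigma_1$ and $\sigma_2$ independent given $T$. The probability of an outcome depends only on the numbers $|\sigma_i\cap Q|$. Hence, given $\sigma_1\setminus T$ and $\sigma_2\setminus T$, the word $T$ is a uniform bijection between two fixed sets.

The permutations $a_1\cup\sigma_1$ and $a_2\cup\sigma_2$ have $\ell+w+e$ agreements, where
\[
e=|\sigma_1\cap a_2|+|\sigma_2\cap a_1|+|(\sigma_1\cap\sigma_2)\setminus T|.
\]
Each of the first two terms has mean at most $2\cdot(n/3)/(2n/3)=1$. Given $T$, suppose that $Q$ has $p$ rows and $q$ columns not used by $T$. By symmetry, each of the $pq$ corresponding cells lies in $\sigma_i$ with probability at most $1/\max\{p,q\}$. So the third term also has mean at most $1$.

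By Markov's inequality and Lemma \ref{lem:conc}, with probability at least $1/2$ we have $e\le\Delta$ and each $\sigma_i$ is within distance $11\Delta$ of $\F(a_i)$. Let $D$ consist of the first $2w$ rows of $T$. Condition on $\sigma_1\setminus T$, on $\sigma_2\setminus T$ and on the part of $T$ outside $D$, in such a way that this event keeps probability at least $1/2$. This fixes $D$, $e$, the set $Z$ of the $2w$ columns of $T_D$, and the restrictions $u_i$ of $a_i\cup\sigma_i$ to $[n]\setminus D$. We have $|u_1\cap u_2|=\ell-w+e$.

For at least $(2w)!/2$ bijections $z:D\to Z$, there are $b_1(z),b_2(z)\in\F$ with $|b_i(z)\triangle(u_i\cup z)|\le22\Delta$. If $C_3$ is large, then $22\Delta\le\kappa w$ and $2w\ge\sqrt n$. Also $(2w)!/2\ge(2w)^{(1-\kappa)2w}$. So Lemma \ref{lem:repair} gives two members of $\F$ with exactly $\ell$ agreements, a contradiction.
\end{proof}

\section{Proof of the approximation theorem}\label{sec:approx}

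A family $\A$ of partial permutations is \emph{$t$-intersecting} if $|a\cap a'|\ge t$ for all $a,a'\in\A$, including $a=a'$. The next lemma uses the peeling procedure of Kupavskii and Zakharov \cite{kz}, and the estimate \eqref{eq:layers} is essentially that of Kupavskii \cite{kup}. We include the proof, since we need the precise form of (2).

\begin{lem}\label{lem:peel}
Let $\A$ be a $t$-intersecting family of partial permutations of size at most $t+10^{-7}n$, and let $\J=\bigcup_{a\in\A}\langle a\rangle$.
\begin{enumerate}
\item Either $\J$ is contained in a $t$-star, or $|\J|\le0.8(n-t)!$.
\item If $\Gamma\ge0$ and $|\F\cap\J|\ge e^{-\Gamma}(n-t)!$, then some subset $b$ of a member of $\A$ has $t\le|b|\le t+\Gamma+3$ and $\mu(\F(b))\ge e^{-\Gamma-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $\A$, and do the following for $j=\lfloor10^{-7}n\rfloor,\dots,1,0$ in turn. First \emph{reduce} the current family: replace members by proper subsets for as long as this can be done while keeping the family $t$-intersecting. Then remove the set $\W_j$ of members of size $t+j$. Every member of $\A$ contains a member of some $\W_j$. We claim that
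\begin{equation}\label{eq:layers}
|\W_j|\le\sum_{i=0}^j\binom ti\binom ji^2(j+1)^{j-i}.
\end{equation}

This is clear for $j=0$. Let $j\ge1$ and $\W_j\ne\emptyset$, and consider the reduced family at stage $j$. If $X$ is a proper subset of a member and $|X|\ge t$, then some member $a_X$ has $|X\cap a_X|<t$. In particular, there are members $a,a'$ with $|a\cap a'|=t$. A member of $\W_j$ that omits exactly $i$ cells of $a\cap a'$ contains at least $i$ cells of each of $a\setminus a'$ and $a'\setminus a$. So it contains one of at most $\binom ti\binom ji^2$ specified sets of size $t+i$. Further, a member containing a set $X$ as above meets $a_X\setminus X$, and omits at most $j$ of its cells. So it contains one of at most $j+1$ specified cells outside $X$. Applying this $j-i$ times proves \eqref{eq:layers}.

Put $\nu_j=|\W_j|(n-t-j)!/(n-t)!\le|\W_j|(0.7n)^{-j}$. We have $\binom ti\le(0.28n)^i/i!$ and $\binom ji\le(100/99)^i100^{j-i}$, so
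\[
\nu_j\le\sum_{i=0}^j\frac{0.41^i}{i!}\,500^{-(j-i)}.
\]
The right-hand side is the coefficient of $y^j$ in $e^{0.41y}/(1-y/500)$. Hence
\[
\sum_{j\ge1}\nu_j\le0.51,\qquad\sum_{j\ge2}\nu_j\le0.1,\qquad\sum_{j\ge0}e^j\nu_j\le4.
\]

If $\W_0=\emptyset$, then $|\J|\le0.51(n-t)!$. Otherwise $\W_0=\{a\}$. All members of the reduced family at stage $1$ then contain $a$, so $\W_1=\emptyset$ and $|\J\setminus\langle a\rangle|\le0.1(n-t)!$. If there is $\tau\in\J\setminus\langle a\rangle$, then every member of $\J\cap\langle a\rangle$ meets $\tau\cap R(a)$. At least a third of $\langle a\rangle$ fails to do so, by the usual count of derangements. In that case $|\J|\le(2/3+0.1)(n-t)!$. This proves (1).

For (2), the stars from the layers $j>\Gamma+3$ cover at most $4e^{-\Gamma-3}(n-t)!\le\frac12e^{-\Gamma}(n-t)!$ permutations. The other stars have total size at most $2(n-t)!$. So $\F$ has density at least $e^{-\Gamma}/4$ in one of them.
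\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $\theta>0$ be an absolute constant, small in terms of $\eta$ and $C_3$. We extract stars greedily, as in the spread approximation method \cite{kz}.

Let $\F'$ be the part of $\F$ not yet covered. While $|\F'|\ge\exp(-10^{-12}\theta^2n)(n-t)!$, Proposition \ref{prop:dense} gives $a_0$ with $|a_0|=t+o(n)$ and $\mu(\F'(a_0))\ge e^{-\theta^2n}$. Choose $a\supset a_0$ maximizing $\mu(\F'(a))e^{-\theta|a|}$. Then $|a\setminus a_0|\le\theta n$, and $\F'(a)$ is $\theta$-global with measure at least $e^{-\theta^2n}$. Add $a$ to a family $\A$, remove $\langle a\rangle$ from $\F'$, and repeat. At the end, the stars of $\A$ cover all but $\exp(-10^{-12}\theta^2n)(n-t)!$ members of $\F$, and $\bigl||a|-t\bigr|\le2\theta n$ for all $a\in\A$.

By Lemma \ref{lem:near}, any $a,a'\in\A$ satisfy either $|a\cap a'|\ge t$ or $|a\cap a'|<t-\eta n$. Write $a\sim a'$ in the first case. This relation is reflexive, since $|a|\ge t-2\theta n$. It is transitive, since $a\sim a'\sim a''$ implies $|a\cap a''|\ge2t-|a'|\ge t-2\theta n$. So $\A$ splits into $t$-intersecting classes.

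We claim that there are at most three classes. If $a\not\sim a'$, then Lemma \ref{lem:far} with $\Gamma=\theta^2n$ gives
\[
|R(a)\cap R(a')|\le t(n-t)+O(C_3\theta n^2)\le0.201n^2.
\]
Each free square has side at least $0.723n$, so any two share at least $0.446n$ columns. Now take four of the squares. A row that meets exactly $r$ of them is shared by $\binom r2\ge2r-3$ pairs. Hence some two share at least $(8\cdot0.723-3)n/6=0.464n$ rows. Since $0.446\cdot0.464>0.206$, these two belong to the same class. This proves the claim.

For each class, take the union of its stars, and replace it by a $t$-star if it is contained in one. By Lemma \ref{lem:peel}(1), this proves part (1), together with the last assertion of the theorem.

For part (2), we may assume that $\lambda$ exceeds a large constant, since $|\F|\le4(n-t)!$ by part (1). Put $\Gamma=c'\lambda^2\le c'\lambda\sqrt n\le c'n$, where $c'>0$ is a small absolute constant. It suffices to show that at most one class covers $e^{-\Gamma}(n-t)!$ or more members of $\F$.

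Suppose that two classes do, and let $b_1,b_2$ be given by Lemma \ref{lem:peel}(2), with $|b_1|\le|b_2|$. Then $|b_1\cap b_2|<t-\eta n$, so Lemma \ref{lem:far} applies with $\Gamma+2$ in place of $\Gamma$. Using \eqref{eq:k0}, we get
\[
t+C_3\sqrt{(\Gamma+2)n}\ge\frac{(n-2t-2\Gamma-6)^2}{n-t}\ge t+2\lambda\sqrt n-6\Gamma-18.
\]
This is false when $c'$ is small and $\lambda$ is large.
\end{proof}

\begin{remark}\label{rem:exact}
Let $t\le c''n/\log n$ for a small constant $c''>0$, and suppose that $|\F|\ge(n-t)!$. Then the family $\J$ in Theorem \ref{thm:approx}(2) is a $t$-star $\langle a\rangle$, and $|\J\setminus\F|\le|\F\setminus\J|\le e^{-\Omega(n)}(n-t)!$. Suppose that $\tau\in\F\setminus\J$, and fix $\ell-|\tau\cap a|$ of the at least $n-2t$ cells of $\tau\cap R(a)$. At least $n^{-t}(n-t)!/3$ members of $\J$ contain these cells and no other cell of $\tau\cap R(a)$. None of them lies in $\F$, a contradiction. So $\F=\J$. This recovers the main theorem of \cite{el}, in the range obtained in \cite{kls}.
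\end{remark}

\section{Constructions, and the proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{lem}\label{lem:union}
Let $t\le n/2$ and $\Delta\ge8$. Let $a_1,\dots,a_N$ be partial permutations of size $t$ such that
\[
|a_i\cap a_j|+\frac{|R(a_i)\cap R(a_j)|}{n-t}\le t-\Delta\qquad\text{for all }i\ne j.
\]
Then $M(n,t)\ge N\bigl(1-4Ne^{-\Delta^2/(512n)}\bigr)(n-t)!$.
\end{lem}

\begin{proof}
For $\sigma\in S_n(a_i)$, keep the permutation $a_i\cup\sigma$ if, for every $j\ne i$,
\[
|\sigma\cap R(a_j)|\le\frac{|R(a_i)\cap R(a_j)|}{n-t}+\frac\Delta4\qquad\text{and}\qquad|\sigma\cap a_j|\le\frac\Delta4.
\]
The left-hand sides have means $|R(a_i)\cap R(a_j)|/(n-t)$ and at most $1$, respectively. By Lemma \ref{lem:conc}, we discard at most a proportion $4Ne^{-\Delta^2/(512n)}$ of each star. Permutations kept from the same star have at least $t$ agreements. Permutations kept from different stars have at most $t-\Delta/4\le t-2$ agreements, and in particular are distinct.
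\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
For (2), take three partial permutations of size $t$ with pairwise disjoint domains and pairwise disjoint ranges. We may assume that $|\lambda|\ge1$, by enlarging $C$. By \eqref{eq:k0}, Lemma \ref{lem:union} applies with $\Delta=2|\lambda|\sqrt n$.

For (3), let $\alpha=t/n$, so that $\alpha-(1-\alpha)^3\ge\epsilon$. Choose partial permutations of size $t$ uniformly and independently. Two of their free squares share on average $(1-\alpha)^2n$ rows and as many columns, and two of the partial permutations share on average at most one cell. By Lemma \ref{lem:conc}, a given pair satisfies the hypothesis of Lemma \ref{lem:union} with $\Delta=\epsilon n/2$, except with probability $e^{-\Omega(\epsilon^2n)}$. So we may take $N=\lceil2e^{c\epsilon^2n}\rceil$ for a small $c>0$.

For (1), take $a_1,a_2$ of size $t$, with disjoint domains and disjoint ranges. For uniform $\sigma\in S_n(a_2)$, the variable $X=|\sigma\cap R(a_1)|$ is hypergeometric with mean $k_0$ and variance $\Theta(n)$. For all integers $v$ with $n-3t\le v\le n-2t$, Stirling's formula gives
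\[
\Pr[X=v]=\binom{n-2t}{v}\binom{t}{n-2t-v}\Big/\binom{n-t}{t}\ge n^{-1/2}\exp\bigl(-O(1+(v-k_0)^2/n)\bigr).
\]
Put $\Delta=\lceil\epsilon(1+|\lambda|)\sqrt n\rceil$. Since $|\lambda|\le0.06\sqrt n$ and $t-(n-3t)\ge4\epsilon n$, the interval $[t-2\Delta-\sqrt n,\ t-2\Delta]$ lies in this range. Summing over it and using \eqref{eq:k0}, we find that $p=\Pr[X\le t-2\Delta]\ge e^{-O(1+\lambda^2)}$.

Keep the members of $\langle a_1\rangle$ that contain fewer than $\Delta$ cells of $a_2$. Keep also the members of $\langle a_2\rangle$ that contain fewer than $\Delta$ cells of $a_1$ and have $X\le t-2\Delta$. Permutations kept from different stars have at most $t-2$ agreements. The proportion of either star that contains $\Delta$ or more fixed cells of the other is at most $\binom t\Delta(n-t-\Delta)!/(n-t)!\le1/\Delta!$. This is $o(p)$, because $\Delta\ge\epsilon(1+\lambda^2)$ and $\Delta\to\infty$. Hence $M(n,t)\ge(1+p/2)(n-t)!$.
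\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bounds follow from Theorem \ref{thm:approx}, since each approximating family has size at most $(n-t)!$. The lower bounds are given by a $t$-star and by Proposition \ref{prop:lower}(2).
\end{proof}

\section{Conclusion and open problems}\label{sec:conc}

We have not determined $M(n,t)$ asymptotically for $t>0.2766n$. Lemma \ref{lem:union} suggests that the jump from $1$ to $3$ is the first step of a staircase. For $0<\alpha<\alpha_0$, let $N(\alpha)$ be the largest number of product sets in $[0,1]^2$, each with both sides of measure $1-\alpha$, whose pairwise intersections have measure less than $\alpha(1-\alpha)$. This number is finite by the Cauchy--Schwarz inequality.

\begin{conj}
If $t/n\to\alpha\in(0,\alpha_0)$ and $N$ is continuous at $\alpha$, then $M(n,t)=(N(\alpha)+o(1))(n-t)!$.
\end{conj}

Theorem \ref{thm:main} confirms this for $\alpha<0.2766$, and Proposition \ref{prop:lower}(3) shows that the ratio is unbounded beyond $\alpha_0$. The main obstacle is Proposition \ref{prop:dense}. Two stars in general position can be coupled so as to have about $(1-\alpha)^3n$ agreements, but our simultaneous coupling of all stars achieves only a little more than $(1-\alpha)^4n$. By \eqref{eq:numbers}, this is just enough to pass $\alpha_*$.

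Two finer questions also remain. Does $M(n,t)/(n-t)!$ converge when $\lambda$ tends to a finite limit, and if so, to what function of that limit? And for $t/n\to\alpha\in(1/4,\alpha_*)$, what is the exact exponential rate at which $M(n,t)/(n-t)!-1$ tends to zero?

\end{document}
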